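\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{\mathfrak C}
\newcommand{\End}{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newtheorem{maintheorem}{Theorem}
\newtheorem{mainquestion}[maintheorem]{Question}

\title{On conjugacy classes in stable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aguzarov, Farey and Goode proved in 1991 that an infinite superstable group has infinitely many conjugacy classes. We prove this for all infinite stable groups.

The problem reduces to connected stable groups of finite exponent. We show that in such a group the Sylow 2-subgroups and their normalizers are connected, and that the center of a Sylow 2-subgroup is strongly closed. If, moreover, every element of odd order is conjugate to its inverse, then the group is a nilpotent 2-group.
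\end{abstract}
\footnotetext{2020 MSC: Primary 03C45, Secondary 03C60, 20E45, 20F11, 20F50}
\footnotetext{Key words and phrases: stable group, conjugacy class, Sylow 2-subgroup, generic type, real element}

\section{Introduction}

Recall that a group is stable if it is definable in a model of a stable theory. Abelian groups and algebraic groups over algebraically closed fields are stable, and a recurring problem is to decide which of the pathologies of infinite groups are excluded by stability. One of the oldest of them is an infinite group with finitely many conjugacy classes. Higman, Neumann and Neumann \cite{HNN} embedded every torsion-free group into a group with two classes. Finitely generated examples were found by Ivanov (of large prime exponent $p$, with $p$ classes \cite[Theorem 41.2]{Ol}) and by Osin (with two classes \cite{Os}).

Such groups entered model theory through Reineke's proof that minimal groups are abelian \cite{R}. His argument, in the form given by Poizat \cite[Theorem 3.10]{P}, shows that an infinite group with exactly two conjugacy classes is unstable. (Milliet \cite[Proposition 3.1]{M} proved an analog for weakly small groups.) This leads to

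\begin{mainquestion}\label{question:main}
Does every infinite stable group have infinitely many conjugacy classes?
\end{mainquestion}

Aguzarov, Farey and Goode \cite{AFG} gave a positive answer for superstable groups. To our knowledge, the general case has remained open. Much of what is available in the superstable context is missing here. There is no rank to use in an induction. Infinite superstable fields are algebraically closed \cite{CS} and infinite superstable groups have infinite abelian subgroups \cite{BL}, but we can assume neither property of stable structures. In particular, we have to allow for definable sections resembling free Burnside groups of odd exponent. Our main result answers Question \ref{question:main}.

\begin{maintheorem}\label{theorem:main}
Every infinite stable group has infinitely many conjugacy classes.
\end{maintheorem}

In Section \ref{section:exponent}, we check that a counter-example would have finite exponent. The rest of the paper studies involutions in stable groups of finite exponent, and it also gives the following.

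\begin{maintheorem}\label{theorem:sylow}
Let $G$ be a connected stable group of finite exponent, and let $S$ be a Sylow 2-subgroup of $G$. Then:\\
(i) $S$ and $N_G(S)$ are definable and connected.\\
(ii) Every element of $S$ which is conjugate in $G$ to an element of $Z(S)$ belongs to $Z(S)$.\\
(iii) If every element of odd order is conjugate to its inverse, then $G=S$, and so $G$ is nilpotent.
\end{maintheorem}

Parts (i) and (ii) are proved in Section \ref{section:sylow}. The model for (i) is the theorem of Borovik, Burdges and Cherlin \cite{BBC} that a finite Sylow 2-subgroup of a connected group of finite Morley rank is trivial. We borrow their device of a covariant map from the group to a subgroup. Since our groups are periodic, such a map can be obtained from a group word, with no rank computations. For (ii), we combine the classical method of maximal Sylow intersections with an alternating sum of the Chevalley--Warning kind.

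In Section \ref{section:real}, we finish the proofs of both theorems. If there are finitely many conjugacy classes, then a generic element of the connected component of any definable subgroup is conjugate to its inverse. We isolate a weak form of this property, which, unlike the original assumption, survives an induction on the nilpotency class of $S$. The induction ends in a configuration familiar from the work of Suzuki and Bender on finite groups with a strongly embedded subgroup (see \cite{Be}). As in that theory, we use the set of elements of a two-point stabilizer inverted by an involution.

\section{Definitions and basic facts}\label{section:facts}

We work in a monster model $\C=\C^{eq}$ of a stable theory. ``Definable'' means ``definable with parameters'', and from now on a stable group is a group definable in $\C$. Thus, definable subgroups and their quotients by definable normal subgroups are again stable groups. Being infinite and having exactly $k$ conjugacy classes are preserved by elementary equivalence, so this convention is harmless for Theorem \ref{theorem:main}. Sets of parameters are small.

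We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. An element $g$ inverts $x$ if $x^g=x^{-1}$, and $x$ is real in $G$ if it is inverted by an element of $G$. Each element $x$ of finite order is uniquely a product of a 2-element and an element of odd order which commute. They are powers of $x$, called the 2-part and the odd part of $x$. A Sylow 2-subgroup is a maximal 2-subgroup.

We will use the following properties of two distinct involutions $a,b$ whose product has finite order. If the order of $ab$ is odd, then $a^j=b$ for some involution $j \in \langle a,b\rangle$. If it is even, then the involution $c$ of $\langle ab\rangle$ commutes with $a$ and $b$, and each of $ac$, $bc$ is conjugate in $\langle a,b \rangle$ to $a$ or to $b$.

The next three facts are standard, and can be found in \cite{P} or \cite{W1}. The first one goes back to Baldwin and Saxl \cite{BS}. A family of subgroups is uniformly definable if all its members are defined by instances of a single formula.

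\begin{fact}\label{fact:chain}
For every uniformly definable family of subgroups of a stable group there is $m$ such that each intersection of members of the family is an intersection of at most $m$ of them, and each chain of such intersections has at most $m$ terms.
\end{fact}

In particular, centralizers of arbitrary subsets are definable and satisfy both chain conditions. If $H$ is a definable subgroup and $H \leq H^g$ or $H^g \leq H$, then $H^g=H$. A uniformly definable family of subgroups of finite index has intersection of finite index, so it is finite.

The connected component $G^0$ of a stable group $G$ is the intersection of its definable subgroups of finite index, and $G$ is connected if $G=G^0$. Let $A$ be a set over which $G$ is defined. To shorten the terminology, by a {\em generic of $G$ over $A$} we always mean a realization of the principal generic type over $A$, i.e., of the generic type of $G^0$.

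\begin{fact}\label{fact:generic}
Let $G$ be a stable group defined over $A$.\\
(i) Generics of $G$ over $A$ exist, belong to $G^0$, and all have the same type over $A$.\\
(ii) If $x$ is generic over $A$, then so is $x^{-1}$. If $g \in G^0$ and $x$ is generic over $A,g$, then so is $gx$. In particular, each element of $G^0$ is a product of two generics over $A$.\\
(iii) A generic over $A$ does not belong to any $A$-definable subgroup of infinite index.
\end{fact}

A tuple $(x_1,\dots,x_m)$ is a generic sequence of $G$ over $A$ if each $x_i$ is generic over $A,x_1,\dots,x_{i-1}$. All generic sequences of a given length have the same type over $A$.

\begin{fact}\label{fact:field}
(i) The multiplicative group of an infinite stable field is connected.\\
(ii) Each nilpotent subgroup of a stable group is contained in a definable nilpotent subgroup.
\end{fact}

Sylow theory for periodic subgroups of stable groups was developed by Poizat and Wagner \cite{PW}. We quote it in the following form. Part (i) is from \cite{W2}, part (ii) from \cite{Br}, and part (iii) from \cite{Ba}.

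\begin{fact}\label{fact:sylow}
(i) In a periodic group with the minimal condition on centralizers, the Sylow 2-subgroups are locally finite and conjugate.\\
(ii) A periodic, locally nilpotent group with the minimal condition on centralizers is nilpotent-by-finite.\\
(iii) A nilpotent-by-finite $p$-group of finite exponent is nilpotent.
\end{fact}

\begin{corollary}\label{corollary:sylow}
Let $G$ be a stable group of finite exponent.\\
(i) The Sylow 2-subgroups of $G$ are nilpotent, definable and conjugate.\\
(ii) For any 2-subgroups $P,Q$ of $G$ there is $c \in \langle P,Q\rangle$ such that $\langle P^c,Q\rangle$ is a 2-group.
\end{corollary}

\noindent
{\em Proof.} The minimal condition on centralizers passes to arbitrary subgroups, so Fact \ref{fact:sylow} applies to all subgroups of $G$. This gives everything except definability. A Sylow 2-subgroup $S$ lies in a definable nilpotent subgroup. The 2-elements of the latter form a definable 2-subgroup containing $S$, hence equal to $S$. \hfill $\square$\\

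We finish with two simple lemmas. The first one describes the locally connected component of a subgroup (cf. \cite{W1}). For a definable subgroup $H$ of a stable group $G$, let $H^\flat$ be the intersection of all conjugates $H^g$, $g \in G$, for which $[H:H \cap H^g]$ is finite. Notice that $(H^g)^\flat=(H^\flat)^g$.

\begin{lemma}\label{lemma:flat}
The group $H^\flat$ is definable, has finite index in $H$, and is normalized by $N_G(H)$. If $g \in G$ and $H^\flat \cap (H^\flat)^g$ has finite index in $H^\flat$, then $(H^\flat)^g=H^\flat$.
\end{lemma}

\noindent
{\em Proof.} The first sentence follows from Fact \ref{fact:chain} and the remark above. In the second one, $(H^\flat)^g$ is an intersection of conjugates of $H$. Each of them contains a subgroup of finite index of $H$, so it contains $H^\flat$. Hence $H^\flat \leq (H^\flat)^g$, and equality follows. \hfill $\square$

\begin{lemma}\label{lemma:normalizer}
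Let $S$ be a connected, nilpotent, stable 2-group of finite exponent, and let $D$ be a proper, definable subgroup of $S$. Then $N_S(D)/D$ has an infinite elementary abelian subgroup.
\end{lemma}

\noindent
{\em Proof.} Put $D_0=D$ and $D_{i+1}=N_S(D_i)$. By nilpotency, this sequence reaches $S$, and by connectedness, $[S:D]$ is infinite. Take the least $i$ for which $[D_{i+1}:D_i]$ is infinite. The conjugates of $D$ under $D_{i+1}$ are uniformly definable subgroups of finite index of $D_i$, so there are finitely many of them. Thus, a subgroup of finite index of $D_{i+1}$ normalizes $D$, and $N_S(D)/D$ is infinite.

A maximal abelian normal subgroup of the nilpotent group $N_S(D)/D$ is its own centralizer, so it is infinite too. Being a 2-group of finite exponent, it has infinitely many involutions. \hfill $\square$

\section{Reduction to groups of finite exponent}\label{section:exponent}

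The methods of this section are standard. The first lemma uses the chain condition in the same way as the argument for two conjugacy classes, and the proposition interprets a field by Schur's lemma.

\begin{lemma}\label{lemma:roots}
Let $G$ be a stable group with $k<\omega$ conjugacy classes, $H$ a definable subgroup of $G$, and $g \in G$.\\
(i) If $g^{2^{k+1}} \in H$, then $g^{2^k} \in H$.\\
(ii) If $g \in H$, then $g^{2^k}=h^{2^{k+1}}$ for some $h \in H$.
\end{lemma}

\noindent
{\em Proof.} Two of the elements $g,g^2,\dots,g^{2^k}$ are conjugate. So, for $y=g^{2^k}$, there is $t \in G$ such that $y^t=y^q$, where $q>1$ is a power of 2. Replacing $t$ by a power of itself, we can assume that $2^{k+1}$ divides $q$.

We claim that if $u^t=u^q \in H$, then $u \in H$. For $v \in G$, let $H(v)$ be the intersection of all conjugates of $H$ containing $v$ (or $G$, if there are none). It is definable, and $H(u)^t=H(u^q)\leq H(u)$. Therefore, $u \in H(u)=H(u^q)\leq H$.

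Taking $u=y$, we get (i). For (ii), take $u=y^{t^{-1}}$. Then $u^t=y=u^q$ and $y \in H$, so $u \in H$, and $h=u^{q/2^{k+1}}$ works. \hfill $\square$

\begin{proposition}\label{proposition:exponent}
A stable group with finitely many conjugacy classes has finite exponent.
\end{proposition}

\noindent
{\em Proof.} Let $G$ be a stable group with $k$ conjugacy classes, and let $n$ be a common multiple of the orders of its torsion elements. Suppose for a contradiction that $G$ has elements of infinite order. Among them, choose $x$ with $C_G(x)$ maximal. Put
$$B=\{b^n : b \in Z(C_G(x))\} \quad \mbox{and} \quad N=N_G(C_G(x)).$$
Then $B$ is a non-trivial, definable, torsion-free abelian group normalized by $N$. By the choice of $x$, all non-trivial elements of $B$ have centralizer $C_G(x)$. So, if two of them are conjugate in $G$, they are conjugate in $N$. Thus, $N$ has finitely many orbits on $B$.

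It follows that $B$ has finitely many $N$-invariant subgroups and all of them are definable. Let $V$ be a minimal non-trivial one, written additively. By Schur's lemma, the ring $\Delta$ of all endomorphisms of $V$ commuting with $N$ is a division ring. It has characteristic zero, as $V$ is torsion-free.

Let us check that $\Delta$ and its action on $V$ are definable. Fix $v \in V \setminus \{0\}$. Each element of $V$ is a sum of elements of the form $\pm v^g$, $g \in N$. The least number of summands is constant on $N$-orbits, so it is bounded by some $m$. For $w \in V$, put
$$\Gamma_w=\Big\{\Big(\sum_{i=1}^m \epsilon_i v^{g_i},\ \sum_{i=1}^m \epsilon_i w^{g_i}\Big) : g_i \in N,\ \epsilon_i \in \{-1,0,1\}\Big\}.$$
The graph of any $\delta \in \Delta$ equals $\Gamma_{\delta(v)}$. Hence, $\Delta$ can be identified with the definable set of those $w$ for which $\Gamma_w$ is the graph of an endomorphism commuting with $N$.

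The center $K$ of $\Delta$ is therefore an infinite stable field. The group $K^\times$ definably permutes the finitely many $N$-orbits on $V$. Since it is connected, it preserves each of them. Let $H=\{g \in N: v^g \in K^\times v\}$. We have just seen that the definable homomorphism $\chi \colon H \to K^\times$ given by $v^g=\chi(g)v$ is onto.

By Lemma \ref{lemma:roots}(ii), for every $\lambda \in K^\times$ there is $\mu \in K^\times$ with $(\lambda\mu^{-2})^{2^k}=1$. So the squares have finite index in $K^\times$, and by connectedness, every element is a square. Taking successive square roots of $-1$, we find $g \in H$ such that $\chi(g)$ has order $2^{k+1}$. Then $\ker \chi$ contains $g^{2^{k+1}}$ but not $g^{2^k}$, which contradicts Lemma \ref{lemma:roots}(i). \hfill $\square$

\section{Some properties of Sylow 2-subgroups}\label{section:sylow}

In this section, nothing is assumed about conjugacy classes. We begin with the finite exponent version of \cite[Theorem 1]{BBC}.

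\begin{lemma}\label{lemma:finite}
Let $G$ be a connected stable group of finite exponent. If a Sylow 2-subgroup $S$ of $G$ is finite, then it is trivial.
\end{lemma}

\noindent
{\em Proof.} Let $\bar s$ enumerate $S$. Choose a set $A$ over which $G$ is defined, containing $S$ and representatives of the finitely many cosets of $C_G(S)$ in $N_G(S)$. Let $x$ be a generic of $G$ over $A$. By Corollary \ref{corollary:sylow}(ii), there is a group word $w$ such that $c=w(\bar s,\bar s^x)$ satisfies $S^c=S^x$. Then $xc^{-1} \in N_G(S)$, so $xc^{-1}h^{-1} \in C_G(S)$ for some $h \in A \cap N_G(S)$. Consider the $A$-definable function
$$\zeta(y)=y\cdot w(\bar s,\bar s^y)^{-1}h^{-1}.$$

Take any $z \in Z(S)$. Since $\bar s^{zx}=\bar s^x$, we have $\zeta(zx)=z\zeta(x)$. As $G$ is connected, $zx$ is generic over $A$, so $\zeta(x)$ and $z\zeta(x)$ have the same type over $A$. The 2-part $t$ of $\zeta(x)$ centralizes $S$, so $t \in S \subseteq A$. Taking the 2-part is a power map on $G$, and hence the 2-part of $z\zeta(x)$ is also $t$. On the other hand, it equals $zt$, because $z$ commutes with $\zeta(x)$. Thus $z=1$. We have shown that $Z(S)$ is trivial, and so is $S$. \hfill $\square$\\

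When $S$ is infinite, we replace the tuple $\bar s^x$ by a generic sequence. Its type depends only on the conjugate subgroup, and not on the conjugating element.

\begin{proposition}\label{proposition:connected}
Let $G$ be a connected stable group of finite exponent, and let $S$ be a Sylow 2-subgroup of $G$. Then $S$ and $N_G(S)$ are connected.
\end{proposition}

\noindent
{\em Proof.} Put $P=S^\flat$ and $N=N_G(P)$. Let $m$ be given by Fact \ref{fact:chain} for the family of all Sylow 2-subgroups of $G$. We say that a tuple from a conjugate $Q$ of $P$ {\em determines} $Q$ if $T^\flat=Q$ for every Sylow 2-subgroup $T$ containing this tuple.\\[2mm]
{\bf Claim.} If $G$, $S$ and $Q$ are defined over $A$, then each generic sequence $(f_1,\dots,f_m)$ of $Q$ over $A$ determines $Q$.\\[2mm]
For $0 \leq i \leq m$, let $D_i$ be the intersection of $Q$ with all Sylow 2-subgroups containing $f_1,\dots,f_i$. These groups form an ascending chain of intersections of Sylow 2-subgroups, and $D_i$ is definable over $A,f_1,\dots,f_i$. If $D_m$ had infinite index in $Q$, then by Fact \ref{fact:generic}(iii), we would have $f_{i+1} \in D_{i+1}\setminus D_i$ for all $i<m$, contrary to the choice of $m$. So $D_m$ has finite index in $Q$. If a Sylow 2-subgroup $T$ contains all the $f_i$'s, then $T^\flat$ is a conjugate of $Q$ which meets $Q$ in a subgroup of finite index. By Lemma \ref{lemma:flat}, $T^\flat=Q$. The claim is proved.\\

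Now we show that $N$ is connected. Suppose $N_1$ is a proper, definable subgroup of finite index of $N$. Fix a finite tuple $\bar e$ which determines $P$. Let $A$ be a small model containing $\bar e$, over which $G$, $S$, $P$ and $N_1$ are defined. Then $A$ meets every left coset of $N_1$ in $N$. Take a generic $x$ of $G$ over $A$, and a generic sequence $\bar f$ of $P^x$ over $A,x$ of length $m$.

By Corollary \ref{corollary:sylow}(ii), there is $c \in \langle \bar e,\bar f\rangle$ such that $\bar e^c$ and $\bar f$ lie in a common Sylow 2-subgroup $T$. Since $\bar e^c$ determines $P^c$ and $\bar f$ determines $P^x$, we get $P^c=T^\flat=P^x$. Hence $xc^{-1} \in N$.

Let $h \in N \cap A$. Then $hx$ is generic over $A$, it is interdefinable with $x$ over $A$, and $P^{hx}=P^x$. So $\bar f$ is a generic sequence of $P^{hx}$ over $A,hx$. Therefore, $(hx,\bar f)$ and $(x,\bar f)$ have the same type over $A$. As $c$ is a word in $\bar e,\bar f$, the elements $hxc^{-1}$ and $xc^{-1}$ also have the same type over $A$, and so they lie in the same left coset of $N_1$. This is impossible, because $N\cap A$ acts transitively on these cosets.

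Thus, $N$ is connected. We have $S \leq N$, and $S/P$ is a finite Sylow 2-subgroup of the connected group $N/P$. By Lemma \ref{lemma:finite}, $S=P$, and so $N=N_G(S)$. Finally, let $S_1$ be a definable subgroup of finite index of $S$. By Fact \ref{fact:chain}, $S_2=\bigcap_{h \in N}S_1^h$ is definable and has finite index in $S$. Lemma \ref{lemma:finite} applied to $N/S_2$ gives $S_2=S$. So $S$ is connected. \hfill $\square$\\

We turn to fusion. The next lemma is purely algebraic. Its point is that a polynomial function of small degree on a large vector space over $\mathbb F_2$ which is constant outside the origin must be constant.

\begin{lemma}\label{lemma:polynomial}
Let a group $L$ act by automorphisms on an abelian group $W$, and let $E\leq L$ be an infinite elementary abelian 2-group. Assume that for some $d \geq 1$ we have $(e_1-1)\cdots(e_d-1)=0$ in $\End(W)$ for all $e_1,\dots,e_d \in E$. If $b \in L$ and $n \geq 1$ satisfy $(eb)^n=1$ for all $e \in E\setminus \{1\}$, then $b^n$ acts trivially on $W$.
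\end{lemma}

\noindent
{\em Proof.} Put $m=nd$, and choose linearly independent $e_1,\dots,e_m \in E$. For $I \subseteq \{1,\dots,m\}$, let $e_I=\prod_{i \in I}e_i$ and $u_I=\prod_{i\in I}(e_i-1)$. We compute in $\End(W)$. We have $e_I=\sum_{J \subseteq I}u_J$, so
$$(e_Ib)^n=\sum_{J \subseteq I}r_J, \quad \mbox{where} \quad r_J=\sum_{J_1\cup \dots \cup J_n=J}u_{J_1}b\cdots u_{J_n}b.$$
Since $u_J=0$ for $|J|\geq d$, we get $r_{\{1,\dots,m\}}=0$. For every other $J$, we have $\sum_{I \supseteq J}(-1)^{|I|}=0$. Hence,
$$0=\sum_I(-1)^{|I|}(e_Ib)^n=b^n+\sum_{I \neq \emptyset}(-1)^{|I|}=b^n-1,$$
as required. \hfill $\square$\\

Let $S$ be a Sylow 2-subgroup of a stable group $G$ of finite exponent, and let $Z$ be a subgroup of $Z(S)$ normalized by $N_G(S)$. For a Sylow 2-subgroup $T=S^g$, put $Z_T=Z^g$. This does not depend on the choice of $g$.

\begin{proposition}\label{proposition:closed}
In the above situation, assume that $S$ is connected. Then $Z_T \cap T' \subseteq Z_{T'}$ for all Sylow 2-subgroups $T,T'$ of $G$.
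\end{proposition}

\noindent
{\em Proof.} Fix $z \in G$. Call a Sylow 2-subgroup $T$ containing $z$ {\em good} if $z \in Z_T$, and {\em bad} otherwise. Suppose for a contradiction that both kinds occur. Choose a good $T$ and a bad $T'$ with $D=T \cap T'$ maximal. Then $D$ contains $z$ and is a proper subgroup of both $T$ and $T'$. By maximality,
\begin{itemize}
\item[$(*)$] two Sylow 2-subgroups whose intersection properly contains $D$ are both good or both bad.
\end{itemize}

Put $L=N_G(D)/D$. By Lemma \ref{lemma:normalizer}, there are an infinite elementary abelian group $E \leq N_T(D)/D$ and an involution $b \in N_{T'}(D)/D$. Notice that $b \notin E$.

We claim that $ab$ has odd order for every $a \in E \setminus \{1\}$. Otherwise, some involution $c \in L$ commutes with $a$ and $b$. The preimages of $\langle a,c\rangle$ and $\langle b,c\rangle$ are 2-groups, so they lie in Sylow 2-subgroups $U$ and $U'$, respectively. Any two consecutive terms of the sequence $T,U,U',T'$ meet in a group properly containing $D$, which contradicts $(*)$.

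So $(ab)^n=1$ for all $a \in E \setminus \{1\}$, where $n$ is the largest odd divisor of the exponent of $G$. The group $L$ acts on $W=Z(D)$, and $z \in W$, since $z \in Z(T)$. Lemma \ref{lemma:polynomial} applies, with $d$ the nilpotency class of $T$. Hence, $b=b^n$ fixes $z$.

Take any $a \in E\setminus\{1\}$. It also fixes $z$, and it is conjugate to $b$ by an element of $\langle a,b\rangle$. Let $g \in N_G(D)$ be a preimage of this element. Then $z=z^g \in Z_{T^g}$, so $T^g$ is good. But $T^g \cap T'$ contains the preimage of $\langle b \rangle$, again a contradiction with $(*)$. \hfill $\square$

\section{Real elements and conjugacy classes}\label{section:real}

It is not clear whether having finitely many conjugacy classes passes to the sections which appear in our induction, so we use the following weaker property.

\begin{definition}
A stable group $G$ of finite exponent has enough real elements if the following holds. Whenever a definable subgroup $H$ of $G$ has a normal Sylow 2-subgroup of infinite index, $H$ contains a non-trivial element of odd order which is real in $G$.
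\end{definition}

\begin{lemma}\label{lemma:enough}
A stable group $G$ of finite exponent with finitely many conjugacy classes has enough real elements.
\end{lemma}

\noindent
{\em Proof.} Let $H$ be a definable subgroup with a normal Sylow 2-subgroup $O$ of infinite index. Choose a set $A$ over which $G$, $H$ and $O$ are defined and which meets every conjugacy class of $G$. Let $x$ be a generic of $H$ over $A$. Since $x$ and $x^{-1}$ have the same type over $A$, they are conjugate in $G$. So every power of $x$ is real in $G$. As $x \notin O$, the odd part of $x$ is non-trivial. \hfill $\square$\\

The next lemma locates an inverting element. The two lemmas after it will provide the final contradiction.

\begin{lemma}\label{lemma:inverting}
Let $G$ be a stable group of finite exponent, $s \neq 1$ a real element of odd order, and $P$ a 2-subgroup of $C_G(s)$. Then some Sylow 2-subgroup of $G$ contains both $P$ and an element inverting $s$.
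\end{lemma}

\noindent
{\em Proof.} The group $C_G(s)$ has index 2 in $C^*=\{g \in G: s^g=s^{\pm 1}\}$. The 2-part of an element inverting $s$ also inverts $s$, so some Sylow 2-subgroup of $C^*$ is not contained in $C_G(s)$. By conjugacy, none of them is. Take one containing $P$, and extend it to a Sylow 2-subgroup of $G$. \hfill $\square$

\begin{lemma}\label{lemma:abelian}
Let $M$ be a stable group of finite odd exponent, $\sigma$ a definable automorphism of $M$, and $I=\{x \in M: \sigma(x)=x^{-1}\}$. If finitely many left translates of $I$ cover $M$, then $M$ is abelian-by-finite.
\end{lemma}

\noindent
{\em Proof.} Write $M=FI$ with $F$ finite, and let $M$ and $\sigma$ be defined over $A \supseteq F$. There is $v \in F$ such that all generics over $A$ lie in $vI$. Every such generic $x$ satisfies
$$\sigma(x)=\sigma(v)x^{-1}v.$$
Put $t=v\sigma(v)$. Since $x^{-1}$ is generic too, the equality $\sigma(x^{-1})=\sigma(x)^{-1}$ gives $txt=x$. So $x$ inverts $t$. As both elements have odd order, $t=1$.

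Let $y$ be generic over $A,x$. Then $xy$ is generic over $A$, and $\sigma(xy)=\sigma(x)\sigma(y)$ gives $y^{-1}x^{-1}=x^{-1}ty^{-1}$. So $x$ commutes with $y$. By Fact \ref{fact:generic}(ii), $x$ centralizes $M^0$. This holds for every generic $x$, so $M^0$ is abelian. Then $Z(C_M(M^0))$ is a definable abelian subgroup containing $M^0$, and it has finite index by Fact \ref{fact:generic}(iii). \hfill $\square$

\begin{lemma}\label{lemma:orbits}
If an abelian-by-finite group $M$ of finite exponent acts by automorphisms with finitely many orbits on an elementary abelian 2-group $E$, then $E$ is finite.
\end{lemma}

\noindent
{\em Proof.} A subgroup of finite index still has finitely many orbits, so we can assume that $M$ is abelian. The $\mathbb F_2[M]$-module $E$ has finitely many submodules, hence a finite composition series. Each composition factor is isomorphic to the quotient of $\mathbb F_2[M]$ by a maximal ideal. This quotient is a field generated over $\mathbb F_2$ by roots of unity of bounded order, so it is finite. \hfill $\square$

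\begin{proposition}\label{proposition:main}
Let $G$ be a stable group of finite exponent with enough real elements, and assume that a Sylow 2-subgroup $S$ of $G$ is connected. Then $S$ is normal and has finite index in $G$.
\end{proposition}

\noindent
{\em Proof.} We start with an observation.
\begin{itemize}
\item[(1)] If $s \in N_G(S)$ has odd order and is inverted by some $w \in S$, then $s=1$.
\end{itemize}
Indeed, $s^{-2}=[s,w] \in S$. If $S$ is normal, then (1) and Lemma \ref{lemma:inverting} show that $G$ has no non-trivial real elements of odd order. Since $G$ has enough real elements, $[G:S]$ is finite. So it is enough to prove that $S$ is normal.

We use induction on the nilpotency class $d$ of $S$. The case $d=0$, i.e., $S=\{1\}$, is clear. Let $d \geq 1$, and suppose for a contradiction that $S$ is not normal.

Put $Z=Z(S)^\flat$. By Lemma \ref{lemma:flat}, $Z$ is normalized by $N_G(S)$, so Proposition \ref{proposition:closed} applies to the groups $Z_T=Z(T)^\flat$. Moreover, $S/Z$ has class less than $d$. For $d=1$, this holds because $Z$ has finite index in the connected group $S$. For $d>1$, let $y$ belong to the term $\gamma_{d-1}(S)$ of the lower central series. Then $x \mapsto [y,x]$ is a definable homomorphism from $S$ to $Z(S)$, and by connectedness, its image lies in $Z$. So $\gamma_d(S) \leq Z$.\\[2mm]
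{\bf Claim 1.} If $T$ and $T'$ are distinct Sylow 2-subgroups, then $Z_T \neq Z_{T'}$.\\[2mm]
Put $C=C_G(Z)$. Then $S/Z$ is a connected Sylow 2-subgroup of $C/Z$. We check that $C/Z$ has enough real elements. Let $H/Z$ be a definable subgroup of $C/Z$ with a normal Sylow 2-subgroup of infinite index. Then $H$ has the same property, so it contains an element $s \neq 1$ of odd order which is real in $G$. By Lemma \ref{lemma:inverting}, there is a Sylow 2-subgroup $U \geq Z$ containing an element $w$ which inverts $s$. Proposition \ref{proposition:closed} gives $Z \leq Z_U \leq Z(U)$, so $w \in C$. Thus, $sZ$ is non-trivial, of odd order, and real in $C/Z$.

By the induction hypothesis, $[C:S]$ is finite. If $Z_T=Z$, then $T \leq C$, so $T \cap S$ has finite index in the connected group $T$, and $T=S$. The claim follows by conjugacy.\\

Choose a pair of distinct Sylow 2-subgroups $T,T'$ with $Z_T \cap Z_{T'}$ maximal. After conjugating, we can assume that one of them is $S$. Denote the other one by $S'$, and put
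$$Z'=Z_{S'} \quad \mbox{and} \quad R=Z \cap Z'.$$
By Claim 1 and Lemma \ref{lemma:flat}, $R$ has infinite index in both $Z$ and $Z'$. We will repeatedly use the following.
\begin{itemize}
\item[(2)] If a Sylow 2-subgroup $T$ contains $R$ and an element of $Z \setminus R$, then $T=S$. If it contains $R$ and an element of $Z' \setminus R$, then $T=S'$.
\end{itemize}
Indeed, in the first case, Proposition \ref{proposition:closed} gives $Z\cap Z_T \supseteq Z \cap T \supsetneq R$, so $T=S$ by the maximality of $R$. The second case is symmetric.

Both $S$ and $S'$ centralize $R$. Put $L=C_G(R)/R$. Let $E$ and $E'$ be the subgroups of $L$ consisting of the elements of order at most 2 in $Z/R$ and in $Z'/R$, respectively. They are infinite and intersect trivially.\\[2mm]
{\bf Claim 2.} For all $a \in E \setminus \{1\}$ and $a' \in E' \setminus \{1\}$, the order of $aa'$ is odd.\\[2mm]
Otherwise, let $c$ be the involution of $\langle aa'\rangle$. The preimage of $\langle a,c\rangle$ is a 2-group, so by (2), it lies in $S$. Since $ac$ is conjugate in $L$ to $a$ or to $a'$, a preimage of $ac$ belongs to $S \cap Z_T$ for some Sylow 2-subgroup $T$. By Proposition \ref{proposition:closed}, it belongs to $Z$. Hence $c \in Z/R$. By symmetry, $c \in Z'/R$, so $c=1$, a contradiction.\\

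Now, consider the definable groups
$$M=C_G(R) \cap N_G(S) \cap N_G(S') \quad \mbox{and} \quad O=S \cap S'.$$
A 2-element normalizing a Sylow 2-subgroup belongs to it. So $O$ is a normal Sylow 2-subgroup of $M$, and $M/O$ has odd exponent. The group $M$ acts on $E$ by conjugation, and $O$ acts trivially, because $Z \leq Z(S)$. Fix $a \in E \setminus \{1\}$, and let $V \geq O$ be its stabilizer in $M$.\\[2mm]
{\bf Claim 3.} The group $V/O$ is finite.\\[2mm]
If not, then $V$ contains an element $s \neq 1$ of odd order $n$ which is real in $G$. Let $z \in Z \setminus R$ be a preimage of $a$. Then $z^s=zr$ for some $r \in R$. Since $s$ centralizes $R$, we get $z=z^{s^n}=zr^n$, and so $r=1$. Thus, $s$ centralizes $\langle R,z\rangle$. By Lemma \ref{lemma:inverting} and (2), $s$ is inverted by an element of $S$. As $s \in N_G(S)$, this contradicts (1).\\

Fix also $a' \in E' \setminus \{1\}$. By Claim 2, for each $b \in E \setminus \{1\}$ there is an involution $j_b \in L$ which interchanges $b$ and $a'$ by conjugation. Let $g \in C_G(R)$ be a preimage of $j_b$. Then $S^g$ contains $R$ and a preimage of $a'$, so $S^g=S'$ by (2). In the same way, $(S')^g=S$. Therefore,
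$$k_b:=j_aj_b \in M/R \quad \mbox{and} \quad a^{k_b}=(a')^{j_b}=b.$$
So $M/O$ acts transitively on $E \setminus \{1\}$, and
$$M/R=(V/R)\cdot\{k_b : b \in E \setminus \{1\}\}.$$

A preimage of $j_a$ normalizes $M$ and $O$, so it induces a definable automorphism $\sigma$ of $M/O$. Since $j_a$ inverts every $k_b$, the automorphism $\sigma$ inverts their images in $M/O$. By Claim 3 and the last displayed equality, finitely many left translates of the set of these images cover $M/O$. By Lemma \ref{lemma:abelian}, $M/O$ is abelian-by-finite. But then $E$ is finite by Lemma \ref{lemma:orbits}, a contradiction. \hfill $\square$\\

\noindent
{\em Proof of Theorem \ref{theorem:main}.} Let $G$ be a stable group with finitely many conjugacy classes. We show that $G$ is finite. It has finitely many normal subgroups, so $G^0$ is definable, connected and of finite index. Each conjugacy class of $G$ splits into at most $[G:G^0]$ orbits under $G^0$, so we can assume that $G$ is connected.

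By Proposition \ref{proposition:exponent}, $G$ has finite exponent. By Proposition \ref{proposition:connected}, a Sylow 2-subgroup $S$ of $G$ is connected, and by Lemma \ref{lemma:enough}, $G$ has enough real elements. Hence, $S$ has finite index by Proposition \ref{proposition:main}, and so $G=S$ is nilpotent. Every quotient of $G$ has finitely many conjugacy classes, and thus a finite center. So all factors of the upper central series of $G$ are finite, and $G$ is finite. \hfill $\square$\\

\noindent
{\em Proof of Theorem \ref{theorem:sylow}.} Part (i) is Corollary \ref{corollary:sylow}(i) together with Proposition \ref{proposition:connected}. Part (ii) is Proposition \ref{proposition:closed} for $Z=Z(S)$. Under the assumption of (iii), $G$ clearly has enough real elements, so $G=S$ by Proposition \ref{proposition:main} and connectedness. \hfill $\square$\\

Theorem \ref{theorem:main} is specific to inner automorphisms: the additive group of an algebraically closed field has only two orbits under the multiplicative group. Our proof uses both the chain conditions and the uniqueness of the principal generic type, and we do not know how far the assumption of stability can be weakened.

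\begin{question}
Is there an infinite group with finitely many conjugacy classes whose theory is simple? Is there one whose theory has NIP?
\end{question}

\end{document}
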